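# The LMO invariant classifies graph homology spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two irreducible graph manifolds that are integral homology spheres are homeomorphic if and only if they have the same LMO invariant. This answers a question of Massuyeau and Moussard. We prove the stronger statement that the quantum $PSU(N)$ invariants at prime levels already classify these manifolds. As a consequence, Vassiliev invariants classify knots of zero simplicial volume.

## 1. Introduction

Manifolds are oriented and homeomorphisms preserve orientation. A *graph homology sphere* is an irreducible integral homology 3-sphere all of whose JSJ pieces are Seifert fibered. Apart from $S^3$ and the Poincaré spheres $\pm\Sigma$, these manifolds are aspherical.

The LMO invariant [LMO] is the universal rational finite type invariant of integral homology spheres [Le1]. Whether it separates them is a central open problem [Oh, §11.2]. Bar-Natan and Lawrence [BL] proved that it separates Seifert fibered homology spheres, and that it does not separate lens spaces. To our knowledge this is the best previous separation theorem. Massuyeau and Moussard [MM] proved a splicing formula for the LMO invariant, and asked whether the invariant separates graph homology spheres. For graph manifolds that are not homology spheres, even the set of all Turaev–Viro invariants can fail to separate [Fu, Li].

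Let $\tau^N_M(\xi)$ be the quantum $PSU(N)$ invariant [Le2], normalized to be multiplicative under connected sum. Call $M$ and $M'$ *quantum equivalent* if $\tau_M^N(\xi)=\tau_{M'}^N(\xi)$ for all $N\ge2$ and all roots of unity $\xi$ of prime order $p>N$.

**Theorem 1.** *For graph homology spheres $M$ and $M'$, the following are equivalent:*

1. *$M$ and $M'$ are homeomorphic;*
2. *$M$ and $M'$ have the same LMO invariant;*
3. *$M$ and $M'$ are quantum equivalent.*

There is no restriction on the number of JSJ pieces or on the signature of the plumbing. Moreover, the invariants of the aspherical graph homology spheres satisfy no multiplicative relation.

**Theorem 2.** *The same equivalences hold when $M$ and $M'$ are connected sums, possibly empty, of aspherical graph homology spheres.*

**Corollary 3.**

(a) *Two knots in $S^3$ of zero simplicial volume with the same Vassiliev invariants are isotopic.*

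(b) *Among normal surface singularities with integral homology sphere links, the LMO invariant of the link determines the minimal good resolution graph.*

We do not settle the separation problem for arbitrary homology spheres, and Theorem 2 does not cover nontrivial connected sums with a Poincaré summand.

For an integral homology sphere, the LMO invariant determines every $\tau_M^N(\xi)$, and these numbers are nonzero. This is a theorem of Habiro and Lê [HL, §1.3], which builds on [KLO]. So only (3) ⇒ (1) needs proof.

**Method.** We encode $M$ by a weighted forest (§2) and write $\tau^N_M$ as a sum over colorings of its vertices (§3). At large rank the sum concentrates on small Young diagrams, because the base orbifolds are hyperbolic (§4). Varying the rank, the level and the Galois conjugate then turns quantum equivalence into an exact identity between finite theta series, whose coefficients are universal power series (§5). We prove that these series are algebraically independent (§6), and read the forest off the identity (§7).

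Throughout, $e(x)=\exp(2\pi ix)$.

## 2. The weighted forest

By Neumann's normal form [Ne, §4], a graph homology sphere $M\ne S^3$ is obtained by plumbing along a tree of spheres in which every vertex of valence at most 2 has weight at most $-2$. The plumbing matrix $\Lambda$ has determinant $\pm1$. The set $V$ of *nodes*, the vertices of valence at least 3, is nonempty.

Removing the nodes leaves negative definite chains. We regard two adjacent nodes as joined by an empty chain. For a chain $C$ attached to a node $v$, let $D=\det(-\Lambda_C)$, and let $\beta$ be the same determinant with the vertex next to $v$ deleted. For an empty chain put $(D,\beta)=(1,0)$. Then $0\le\beta<D$ and $\gcd(\beta,D)=1$, and the pair $(D,\beta)$ determines $C$ by continued fractions. A chain attached to only one node is a *leg*.

Let $\mathbf a_v$ be the collection of determinants of the legs at $v$. Let $Q$ be the Schur complement of $\Lambda$ on $V$. Thus
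$$Q_{vv}=\Lambda_{vv}+\sum_{C\text{ at }v}\beta/D,\qquad Q_{vw}=1/D\quad\text{if a chain of determinant $D$ joins $v$ and $w$},$$
and the other entries vanish. The matrix $Q$ is nondegenerate.

The *weighted forest* of $M$ is $\Gamma=(V,Q,(\mathbf a_v))$. Its edges are the pairs $v\ne w$ with $Q_{vw}\neq0$. We assign the empty forest to $S^3$ and disjoint unions to connected sums.

The next lemma is a variant of the classification by splice diagrams [EN].

**Lemma 2.1.** *The elements of $\mathbf a_v$ are pairwise coprime, and $\Gamma$ determines $M$.*

*Proof.* We may assume $\Gamma$ is connected. A *branch* at $v$ is a component $\mathcal B$ of the plumbing tree minus $v$. Put $d_{\mathcal B}=\det(-\Lambda_{\mathcal B})$, and define $d'_{\mathcal B}$ by also deleting the vertex next to $v$. Expansion at $v$ gives
$$\pm1=\det(-\Lambda)=-\Lambda_{vv}\prod_{\mathcal B} d_{\mathcal B}-\sum_{\mathcal B}d'_{\mathcal B}\prod_{\mathcal B'\ne \mathcal B}d_{\mathcal B'}.\tag{2.1}$$
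So the $d_{\mathcal B}$ are pairwise coprime.

Let $Q_{\mathcal B}$ be the restriction of $Q$ to the nodes in $\mathcal B$. Then $d_{\mathcal B}$ is $\det(-Q_{\mathcal B})$ times the determinants of the chains in $\mathcal B$. Hence $\Gamma$ determines each $d_{\mathcal B}$, and likewise $\det(-\Lambda)$. By (2.1) it determines $d'_{\mathcal B}$ modulo $d_{\mathcal B}$. This recovers the legs.

Suppose $\mathcal B$ begins with a chain from $v$ to $w$ with $D>1$. If $d_{\mathcal B}\ne0$, block inversion gives
$$d'_{\mathcal B}/d_{\mathcal B}=\beta/D+D^{-2}\big((-Q_{\mathcal B})^{-1}\big)_{ww}.$$
This recovers $\beta$ modulo $D$, and hence the chain. The same argument applies from $w$ if the branch at $w$ containing $v$ has nonzero determinant.

These two determinants cannot both vanish. If they did, the other branches at $w$ would have determinant $\pm1$. Expanding $d_{\mathcal B}=0$ at $w$ would then show that $D$ divides the number $\beta$ of the chain read from $w$, which is impossible.

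So all chains are determined, and $Q_{vv}$ then determines $\Lambda_{vv}$. ∎

Let $n_v$ be the valence of $v$ in $\Gamma$, and put
$$d_v=n_v+|\mathbf a_v|\ge3,\qquad \kappa_v=d_v-2-\sum_{a\in\mathbf a_v}\frac1a .$$
The number $-\kappa_v$ is the Euler characteristic of the base orbifold at $v$. By coprimality, $\kappa_v>0$ unless $n_v=0$ and $\mathbf a_v=\{2,3,5\}$, which is the case of $\pm\Sigma$.

## 3. A formula for the quantum invariants

Fix the forests to be compared. Choose:

* a common multiple $A$ of all leg determinants;
* a positive integer $B$ such that each matrix $\mathbf Q=BQ$ has even integer entries;
* an arbitrary odd prime $P$;
* a common multiple $N_0$ of $4AP$ and of all nonzero entries of the matrices $\mathbf Q$.

Write $\mathbf Q(j)=j^T\mathbf Qj$. In §§3–5, $N$ is a large multiple of $N_0$, and $p\ge3N^3$ is a prime with $p\equiv-1\pmod{2A}$.

Put $\rho=(\frac{N-1}2,\dots,\frac{1-N}2)$. A dominant weight $\lambda$ is a sequence of integers $\lambda_1\ge\dots\ge\lambda_N$, taken up to translation. Put $\mu=\lambda+\rho$ and
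$$g_i=\lambda_i-\lambda_{i+1},\qquad |\lambda|=\sum_i\min(i,N-i)\,g_i,\qquad 
\chi_\lambda(z)=\prod_{i<j}\frac{z^{\mu_i-\mu_j}-z^{\mu_j-\mu_i}}{z^{j-i}-z^{i-j}}.$$
We use the translation invariant form
$$\langle\mu,\mu'\rangle=N(\mu,\mu')-\Big(\sum\mu_i\Big)\Big(\sum\mu'_i\Big)=\sum_{i<j}(\mu_i-\mu_j)(\mu'_i-\mu'_j).$$

Let $\mathfrak h\subset\mathbb F_p^N$ be the subspace of vectors with sum zero. The $S_N$-orbits of regular elements of $\mathfrak h$ correspond to $N$-subsets of $\mathbb Z/p$ up to translation. For each orbit, cut the circle $\mathbb Z/p$ at a longest gap and lift the subset to $\mathbb Z$. Up to translation, the lift is $\lambda+\rho$ for a dominant weight $\lambda$.

This gives a set $\mathcal C_p$ of representatives. They satisfy $\mu_1-\mu_N\le p-p/N$, and they include every weight with $\mu_1-\mu_N<p/2$.

With $z=e\big(\frac{p+1}{2Ap}\big)$, define
$$W_v(\lambda)=\frac{\prod_{a\in\mathbf a_v}\chi_\lambda(z^{A/a})}{\chi_\lambda(z^A)^{d_v-2}}.\tag{3.1}$$
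For a coloring $\boldsymbol\lambda=(\lambda_v)$ and $x\in\mathbb R$, define
$$\mathcal G_\Gamma(\boldsymbol\lambda;x)=\prod_v e\big(\tfrac12x\mathbf Q_{vv}\langle\mu_v,\mu_v\rangle\big)\prod_{\text{edges }vw}\Big(N^{-N/2}\sum_{\sigma\in S_N}\operatorname{sgn}(\sigma)\,e\big(x\mathbf Q_{vw}\langle\sigma\mu_v,\mu_w\rangle\big)\Big),$$
$$U_\Gamma(x)=\sum_{\boldsymbol\lambda\in\mathcal C_p^V}\mathcal G_\Gamma(\boldsymbol\lambda;x)\prod_vW_v(\lambda_v).$$
Each sum over $S_N$ is, up to a phase, a determinant with entries of modulus one. Hadamard's inequality therefore gives $|\mathcal G_\Gamma|\le1$.

For a nontrivial additive character $\psi$ of $\mathbb F_p$, put
$$S_\psi(\mu,\mu')=\sum_\sigma\operatorname{sgn}(\sigma)\psi((\sigma\mu,\mu')),\qquad\delta_\psi(\mu)=S_\psi(\mu,\rho).$$
Rational numbers inside $\psi$ are reduced modulo $p$. Let $\psi_1(n)=e(n/p)$.

**Proposition 3.1.** *Let $\Gamma$ have $s$ components. For $j\in\mathbb F_p^\times$ and $\psi(\cdot)=\psi_1(\cdot/NBj)$,*
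$$\tau^N_M(\psi(1))=\pm\, C\,\delta_\psi(\rho)^{-s}\,\psi(c|\rho|^2)\,U_\Gamma(j/p).\tag{3.2}$$
*Here $c\in\mathbb Q$ depends only on $M$, and $C\ne0$ depends only on $M,N,p$. For fixed $N$ and $p\to\infty$,*
$$|C|\asymp\prod_v p^{(\kappa_vN^2-(n_v-1)N+1)/2}.\tag{3.3}$$

*Proof.* By multiplicativity we may assume $s=1$. Drop the subscript $\psi$, and let the plumbing tree have $m$ vertices. The standard values of the unknot, the Hopf link and the twist [Le2] give $\tau=F_\Lambda/(F_{(1)}^{\sigma_+}F_{(-1)}^{\sigma_-})$. Here $\sigma_\pm$ count the positive and negative eigenvalues of $\Lambda$, and
$$F_\Lambda=\delta(\rho)^{-m-1}\sum_{\mu_i\in\mathfrak h\text{ regular}}\ \prod_i\delta(\mu_i)^{2-\deg i}\,\psi\big(\tfrac12\Lambda_{ii}(|\mu_i|^2-|\rho|^2)\big)\prod_{\text{edges }ik}S(\mu_i,\mu_k).$$
At a vertex of valence at most 2 we may sum over all of $\mathfrak h$, since $S$ vanishes on singular vectors. For $b\ne0$, completing the square gives
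$$\sum_{\mu\in\mathfrak h}S(\mu',\mu)\,\psi\big(\tfrac b2|\mu|^2\big)S(\mu,\mu'')=\pm N!\,G\,\psi\Big(-\frac{|\mu'|^2+|\mu''|^2}{2b}\Big)S(-\mu'/b,\mu''),$$
where $G=\sum_{\mathfrak h}\psi_1(|\mu|^2/2)$ has modulus $p^{(N-1)/2}$. In particular $F_{(\epsilon)}=\pm N!\,G\,\psi(-3\epsilon|\rho|^2/2)/\delta(\rho)$ for $\epsilon=\pm1$.

Use this identity to sum out the chains. At the end of a leg, regard the factor $\delta(\mu)$ as an edge to a vertex with fixed color $\rho$. The pivots are nonzero modulo $p$, because the chains are negative definite and $p$ is large. We find that $\tau$ equals $\pm(N!\,G)^{-|V|}\delta(\rho)^{-1}\psi(c|\rho|^2)$ times
$$\sum_{\mu_v\text{ regular}}\ \prod_v\frac{\prod_{a\in\mathbf a_v}\delta(\mu_v/a)}{\delta(\mu_v)^{d_v-2}}\,\psi\big(\tfrac12Q_{vv}|\mu_v|^2\big)\prod_{\text{edges }vw}S(Q_{vw}\mu_v,\mu_w).$$
Substitute $\mu_v\mapsto NBj\mu_v$. This replaces each $\delta_\psi$ in the sum by $\delta_{\psi_1}$. Since $\delta_{\psi_1}(\mu/a)=\delta_{\psi_1}(\rho/a)\chi_\lambda(z^{A/a})$, we obtain (3.2).

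Finally, $|\delta_{\psi_1}(\rho/a)|\asymp p^{-N(N/a-1)/2}$, because there are $N(N/a-1)/2$ pairs $i<k$ with $a\mid k-i$. This gives (3.3). ∎

The vertex weights $W_v$ in (3.2) do not depend on $j$. This is what lets us vary the root of unity while keeping them fixed.

## 4. Concentration at large rank

From now on all $\kappa_v$ are positive, unless stated otherwise. Put $K_v=A\kappa_v$, a positive integer.

For $N>2|\lambda|$ we can write $\lambda=(\alpha_1,\alpha_2,\dots,0,\dots,0,\dots,-\beta_2,-\beta_1)$, where $\alpha,\beta$ are partitions and $|\lambda|=|\alpha|+|\beta|$. We identify $\lambda$ with the pair $(\alpha,\beta)$, so that $\lambda$ can be kept fixed as $N$ varies.

Let $h(\square)$ and $\operatorname{ct}(\square)$ denote hook length and content. Let $\|\alpha\|$ be the sum of the squares of the column lengths of $\alpha$. The hook-content formula gives, with $y=z^N$,
$$\chi_\lambda(z)=y^{-|\lambda|}z^{\|\alpha\|+\|\beta\|}\prod_{\square\in\alpha\sqcup\beta}\frac{1-y^2z^{2\operatorname{ct}(\square)}}{1-z^{2h(\square)}}\prod_{i,j}\frac{[\alpha_i+\beta_j]_{ij}\,[0]_{ij}}{[\alpha_i]_{ij}\,[\beta_j]_{ij}},\tag{4.1}$$
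where $[n]_{ij}=1-y^2z^{2(n+1-i-j)}$. Through (3.1) and (4.1), we also regard $W_v(\lambda)$ as a rational function of independent variables $z$ and $y$. Define
$$\Phi_v(x)=\frac{(1-x^{2A})^{d_v-2}}{\prod_{a\in\mathbf a_v}(1-x^{2A/a})},\qquad Y_v(\alpha)=z^{-K_v\|\alpha\|}\prod_{\square\in\alpha}\Phi_v(z^{h(\square)}).$$

**Lemma 4.1.**

(a) *$W_v(\lambda)$ is $y^{K_v|\lambda|}Y_v(\alpha)Y_v(\beta)$ times a product of factors $(1-(yz^n)^{2A/a})^{\pm1}$, with $n\in\mathbb Z$ and $a\in\mathbf a_v\cup\{1\}$.*

(b) *$Y_v(\alpha)$ vanishes to order at least $\kappa_v|\alpha|$ at $z_0=e(1/2A)$.*

(c) *After the substitution*
$$z=z_0\,e(tu/2A),\qquad y=e(t/2A),\tag{4.2}$$
*$W_v(\lambda)$ is holomorphic at $(t,u)=(0,0)$ and divisible by $u^{\lceil\kappa_v|\lambda|\rceil}$. Its value at $t=N/p$, $u=1/N$ is the number (3.1).*

*Proof.* Part (a) follows from (4.1). Part (b) holds because at most $|\alpha|/a$ hook lengths of $\alpha$ are divisible by $a$.

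For (c), each factor $1-(yz^n)^{2A/a}$ is a unit or $t$ times a unit. Each factor $1-z^{2Ah/a}$ is a unit or $tu$ times a unit. So $W_v(\lambda)$ is $t^iu^j$ times a unit, and $j\ge\kappa_v|\lambda|$ by (b). At $u=1/N$, the expression (3.1) is regular at $z=z_0$, since $\chi_\lambda(-1)=\pm\dim\lambda$. Hence $i\ge0$. ∎

The next estimate does not require $\kappa_v>0$.

**Lemma 4.2.** *For $a\mid A$ there is a constant $C_a$ such that*
$$|\chi_\lambda(z^{A/a})|\le N^{C_a}|\chi_\lambda(z^A)|^{1/a}\qquad\text{for all }N,\ p\text{ and }\lambda\in\mathcal C_p.$$

*Proof.* Assume $a\ge2$. On $\mathbb F_p$, define $f(0)=0$ and otherwise
$$f(n)=a\log|1-\psi_1(n/a)|-\log|1-\psi_1(n)|.$$
Put $\mathcal E(\mu)=\sum_{i,j}f(\mu_i-\mu_j)$. We must show $\mathcal E(\mu)\le\mathcal E(\rho)+O(\log N)$.

Let $D_0$ be the even 1-periodic function given on $(0,1)$ by
$$D_0(x)=\frac1x+\sum_{n\ge1}\frac{2x^2}{n(n^2-x^2)}.$$
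It is convex on $(0,1)$, with minimum $D_0(\frac12)=4\log2$. Gauss's digamma theorem says that, for $k\ne0$,
$$\sum_{n\ne0}\log|1-\psi_1(n)|\,\psi_1(-kn)=\log p-\tfrac12D_0(k/p).$$
Put $\sigma(x)=aD_0(ax)-D_0(x)$. Fourier inversion and Parseval's identity give
$$\mathcal E(\mu)=N(a-1)\log p-\frac1{2p}\sum_{k\ne0}\sigma(k/p)\Big|\sum_i e(k\mu_i/p)\Big|^2.\tag{4.3}$$

We have $\sigma\ge0$. For $0<x<1/a$, compare the series term by term. For $1/a<x\le1/2$, we have $D_0(x)\le D_0(1/a)<a+1<aD_0(ax)$.

It remains to bound the sum in (4.3) for $\mu=\rho$. Write $\operatorname{dist}$ for distance to $\mathbb Z$. We have $\sigma(x)=O(x^2)$ near $0$, and $\sigma(x)=O(1/\operatorname{dist}(ax))$ everywhere. Since $a\mid N$, also $\sin^2(\pi Nx)\le\min(1,\pi N\operatorname{dist}(ax))$. Therefore
$$\sigma(x)\frac{\sin^2\pi Nx}{\sin^2\pi x}=O\big(\min(N,1/\operatorname{dist}(ax))\big).$$
The average of this bound over $x=k/p$ is $O(\log N)$. ∎

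**Lemma 4.3.** *For each $R$ there is an $L$ such that, for all large $N$ and all $p$,*
$$\sum_{\lambda\in\mathcal C_p,\ |\lambda|>L}|W_v(\lambda)|\le N^{-R}.$$
*Moreover $\sum_{\lambda\ne0}|W_v(\lambda)|\to0$ as $N\to\infty$, uniformly in $p$.*

*Proof.* The function $\theta^{-1/2}\sin\theta$ first increases and then decreases on $(0,\pi)$. Let $1\le r<N$. Since $p\ge3N^3$, its value at $\pi-\pi/N$ is at least its value at $\pi r/p$. Thus
$$\frac{\sin(\pi n/p)}{\sin(\pi r/p)}\ge(n/r)^{1/2}\qquad\text{for }r\le n\le p-p/N.$$
Taking the product over positive roots gives $|\chi_\lambda(z^A)|\ge(\dim\lambda)^{1/2}$. By Lemma 4.2,
$$|W_v(\lambda)|\le N^{O(1)}(\dim\lambda)^{-\kappa_v/2}.\tag{4.4}$$

We estimate dimensions in the manner of [GLM]. Weyl's formula and the inequality of arithmetic and geometric means give
$$\dim\lambda\ge\prod_k(1+g_k)^{s_k},\qquad s_k=\sum_{i\le k<j}\frac1{j-i}.$$
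With $k'=\min(k,N-k)$, we have $s_k\ge\max(k'/2,\log(N/2))\ge(k'+\log N)/4$. Hence, for each $\varepsilon>0$, the sum $\sum_\lambda(\dim\lambda)^{-\varepsilon}\le\prod_k\zeta(\varepsilon s_k)$ stays bounded as $N\to\infty$.

By (4.4), the weights with $\dim\lambda>N^T$ contribute at most $N^{-R}$, if the integer $T$ is large enough. Now suppose $\dim\lambda\le N^T$. Then $\prod(1+g_k)\le\exp(4T)$. Also, $g_k>0$ implies $\binom Nk\le N^T$, hence $k'\le T$ for large $N$. So $|\lambda|$ is bounded in terms of $T$.

This proves the first claim. The second follows from it and Lemma 4.1(c). ∎

**Lemma 4.4.** *For each large $N$ there is an open interval $I$ around $x_0=1/(N+1)$ such that, for all $p$ and all $x\in I$,*
$$|U_\Gamma(x)/\mathcal G_\Gamma(\mathbf 0;x_0)-1|<1/10.$$

*Proof.* At $x_0$, each edge determinant is either zero or, up to a phase, an $N\times N$ minor of a Fourier matrix of order $N+1$. All such minors have modulus $(N+1)^{(N-1)/2}$. Hence
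$$|\mathcal G_\Gamma(\boldsymbol\lambda;x_0)|\le|\mathcal G_\Gamma(\mathbf 0;x_0)|\qquad\text{and}\qquad|\mathcal G_\Gamma(\mathbf 0;x_0)|\ge N^{-|V|}.$$
Apply Lemma 4.3 with $R=|V|+1$. The finitely many functions $\mathcal G_\Gamma(\boldsymbol\lambda;\cdot)$ with all $|\lambda_v|\le L$ are continuous and independent of $p$, which gives $I$. ∎

## 5. An exact identity between theta series

For $\lambda=(\alpha,\beta)$, put $\operatorname{ch}\lambda=|\alpha|-|\beta|$. For large $N$, the corresponding character $s_\lambda$ of $GL_N$ is a polynomial in the power sums $p_i$ ($i\in\mathbb Z\setminus0$) that does not depend on $N$. It equals $s_\alpha(p_1,p_2,\dots)\,s_\beta(p_{-1},p_{-2},\dots)$ plus terms of lower degree [Ko].

Setting every $p_i$ equal to an indeterminate $\nu$ gives a polynomial $D_\lambda(\nu)$, symmetric in $\alpha$ and $\beta$. Its leading term is $\nu^{|\lambda|}/(H(\alpha)H(\beta))$, where $H$ is the product of the hook lengths.

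Given two forests $\Gamma$ and $\Gamma'$, assign functions $\varphi_v$ to their vertices by one of the following rules.

* **Rule I:** $\varphi_v(\lambda)=D_\lambda(\nu)^{n_v}$.
* **Rule II$_\pm$**, allowed only if neither forest has an edge: $\varphi_v(\lambda)=\nu^{\pm\mathbf Q_{vv}|\lambda|/2}$.

For $j\in\mathbb Z/P$ and $\omega^P=1$, define elements of $\mathbb C(z)[\nu^{\pm1}][[y]]$ by
$$w_v(j)=\sum_{\operatorname{ch}\lambda\equiv j}\varphi_v(\lambda)W_v(\lambda),\qquad 
\Theta_\Gamma(\omega)=\sum_{j\in(\mathbb Z/P)^V}\omega^{\mathbf Q(j)/2}\prod_vw_v(j_v).$$
The first sum runs over pairs of partitions, and converges by Lemma 4.1(a). Exchanging $\alpha$ and $\beta$ shows that $w_v(-j)=w_v(j)$.

**Proposition 5.1.** *Let $M$ and $M'$ be as in Theorem 2 and quantum equivalent. Let $\Gamma,\Gamma'$ be the forests of $M\#M$ and $M'\#M'$. Then, for each allowed rule and each $\omega$ with $\omega^P=1$,*
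$$\Theta_\Gamma(\omega)\,\Theta_{\Gamma'}(1)=\Theta_{\Gamma'}(\omega)\,\Theta_\Gamma(1).\tag{5.1}$$

*Proof.* **Step 1: removing the prefactors.** Squaring (3.2) removes its sign. So, for $j\neq0$,
$$U_\Gamma(j/p)=C''\,\delta_\psi(\rho)^{s-s'}\psi((c'-c)|\rho|^2)\,U_{\Gamma'}(j/p),$$
where $C''\neq0$ is independent of $j$. We claim that $s=s'$ and $c=c'$.

Fix a large $N$. Let $B'$ be a denominator of $c'-c$ and put $\eta=\psi(1/B')$. The prefactor after $C''$ is a rational function $\mathcal R(\eta)$ that does not depend on $p$.

Choose $I$ as in Lemma 4.4 for both forests. The quotient of any two values $\mathcal R(\eta)$ with $j/p\in I$ lies within distance $2/3$ of $1$. On the other hand, $\eta=\psi_1(1/B'NBj)$. By the Weil bound for Kloosterman sums, the pairs $(e(j/p),\eta)$ equidistribute in the torus as $p\to\infty$. So the values of $\eta$ with $j/p\in I$ become dense in the circle.

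If $s\ne s'$, then $\mathcal R$ has a zero or a pole at $1$. If $s=s'$ and $c\ne c'$, then $\mathcal R$ is a nonconstant power of $\eta$. Both cases are impossible, which proves the claim. Thus, for all $N$ and $p$,
$$U_\Gamma(x)U_{\Gamma'}(x')-U_{\Gamma'}(x)U_\Gamma(x')=0\qquad\text{for }x,x'\in\tfrac1p\mathbb Z\setminus\mathbb Z.\tag{5.2}$$

**Step 2: passing to all real $x,x'$.** Let $\Delta_L(x,x')$ be the left side of (5.2), with all sums restricted to $|\lambda_v|\le L$. It is a trigonometric polynomial of degree $O(N^4)$ in each variable. Given $R$, Lemma 4.3 shows that $\Delta_L=O(N^{-R})$ on the grid in (5.2), for all large $L$. If $p\ge N^5$, Bernstein's inequality for derivatives then gives
$$\sup_{x,x'\in\mathbb R}|\Delta_L(x,x')|=O(N^{-R}).\tag{5.3}$$

**Step 3: special values of $x$.** Put $q=e(Nx)$ and $b=q^N$. Weyl's character formula gives
$$\mathcal G_\Gamma(\boldsymbol\lambda;x)=\mathcal G_\Gamma(\mathbf 0;x)\,e(-x)^{\mathbf Q(\operatorname{ch}\boldsymbol\lambda)/2}\,\mathcal H(\boldsymbol\lambda;q,b),$$
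where
$$\mathcal H=\prod_v\big(b^{|\lambda_v|}q^{2\operatorname{ct}(\lambda_v)}\big)^{\mathbf Q_{vv}/2}\prod_{\text{edges }vw}s_{\lambda_v}\big(q^{\mathbf Q_{vw}(\lambda_w+\rho)}\big)\,s_{\lambda_w}\big(q^{\mathbf Q_{vw}\rho}\big).$$
Here $\operatorname{ct}(\lambda)$ is the total content of $\alpha$ and $\beta$. The factor $\mathcal G_\Gamma(\mathbf 0;x)$ depends on $x$ only through $q$.

For even $n\neq0$, the power sum $\sum_iq^{n(\lambda_i+\rho_i)}$ equals
$$\frac{b^{n/2}-b^{-n/2}}{q^{n/2}-q^{-n/2}}$$
plus a Laurent polynomial in $q,b$ that is independent of $N$ and vanishes at $q=1$. So $\mathcal H$ is a rational function of $q,b$ that is independent of $N$. For a positive integer $l$, the function $\mathcal H(\boldsymbol\lambda;q,q^{-l})$ is a Laurent polynomial in $q$, and
$$\mathcal H(\boldsymbol\lambda;q,q^{-l})\big|_{q=1}=\prod_vD_{\lambda_v}(-l)^{n_v}.\tag{5.4}$$

Fix $l$ coprime to $N_0$. By Dirichlet's theorem, $N+l$ is prime for infinitely many $N$. For such $N$, let $r\ne1$ satisfy $r^{N+l}=1$, and choose $x,x'$ with
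$$e(-x)=\omega r,\qquad e(-x')=r.\tag{5.5}$$
Since $P\mid N$, both points have $q=r^l$ and $b=r^{-l^2}$.

At these points, the edge determinants of $\mathcal G_\Gamma(\mathbf 0;x)$ are, up to phases, $N\times N$ minors of Fourier matrices of order $N+l$. The complementary minors are, up to phases, $l\times l$ Vandermonde determinants in distinct $(N+l)$-th roots of unity. Jacobi's identity for complementary minors gives
$$|\mathcal G_\Gamma(\mathbf 0;x)\,\mathcal G_{\Gamma'}(\mathbf 0;x)|\ge N^{-O_l(1)}.\tag{5.6}$$

**Step 4: a formal identity.** Define
$$\Psi_\Gamma(\omega)=\sum_{\boldsymbol\lambda}(\omega r)^{\mathbf Q(\operatorname{ch}\boldsymbol\lambda)/2}\,\mathcal H(\boldsymbol\lambda;r^l,r^{-l^2})\prod_vW_v(\lambda_v),$$
where $r$ is now an indeterminate. By Lemma 4.1(c), this converges in $\mathbb C[r^{\pm1}][[t,u]]$. We claim that
$$\mathcal D:=\Psi_\Gamma(\omega)\Psi_{\Gamma'}(1)-\Psi_{\Gamma'}(\omega)\Psi_\Gamma(1)=0.$$

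Suppose not. Let $f(r)t^iu^j$ be the nonzero term of $\mathcal D$ with $i$ minimal, and then $j$ minimal. Choose $r_0$ on the unit circle with $f(r_0)\ne0$. Let $N\to\infty$ with $N+l$ prime. Choose $r\to r_0$ as in (5.5), and primes $p\asymp N^{j+5}$ with $p\equiv-1\pmod{2A}$. Then $u=1/N$ and $t=N/p\asymp u^{j+4}$.

Let $\mathcal D_L$ be the truncation of $\mathcal D$ to $|\lambda_v|\le L$, and let $\kappa$ be the least $\kappa_v$ in the two forests. The truncation is holomorphic near $t=u=0$, and agrees with $\mathcal D$ modulo $u^{\lceil\kappa L\rceil}$. So, for every large fixed $L$,
$$\mathcal D_L=f(r)t^iu^j+O(t^iu^{j+1})+O(t^{i+1})+O(u^{\kappa L}),$$
and hence $|\mathcal D_L|\asymp N^{-i(j+4)-j}$. But $\Delta_L(x,x')=\mathcal G_\Gamma(\mathbf 0;x)\mathcal G_{\Gamma'}(\mathbf 0;x)\mathcal D_L$. For large $R$ this contradicts (5.3) and (5.6), proving the claim.

**Step 5: changing the expansion point.** The coefficient of each power of $r$ in $\mathcal D$ is a series of products of the $W_v(\lambda)$, with constant coefficients. By Lemma 4.1 it converges in $\mathbb C(y)[[z-z_0]]$. The substitution (4.2) embeds this ring in $\mathbb C((t))[[u]]$, so the sum is zero.

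Every term is regular at $(z,y)=(z_0,0)$, so the sum is also zero in $\mathbb C[[z-z_0,y]]$. By Lemma 4.1(a), only finitely many terms contribute to each power of $y$. Hence $\mathcal D=0$ in $\mathbb C(z)[r^{\pm1}][[y]]$.

For Rule I, set $r=1$. By (5.4) we obtain (5.1) at $\nu=-l$. Each coefficient in $y$ is a polynomial in $\nu$, and there are infinitely many choices of $l$. So (5.1) holds identically.

If there are no edges, each coefficient of $\mathcal D$ in $y$ is a fixed Laurent polynomial in $(r,q,b)$, evaluated at $(r,r^l,r^{-l^2})$. It vanishes for infinitely many $l$, hence identically. Setting $r=q=1$ and $b=\nu^{\pm1}$ gives (5.1) for Rule II$_\pm$. ∎

## 6. Algebraic independence of the vertex weights

Fix one of the rules. The *type* of a vertex $v$ is $\tau=(\mathbf a_v,n_v,\varphi_v)$. The series $w_v(j)$ depends only on the type, and we index all vertex data by types.

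The term of highest degree of $\varphi_\tau(\lambda)$ is $c_\tau(\alpha)c_\tau(\beta)\nu^{k_\tau|\lambda|}$, where

* under Rule I, $k_\tau=n_\tau$ and $c_\tau=H^{-n_\tau}$;
* under Rule II$_\pm$, $k_\tau=\pm\mathbf Q_{vv}/2$, $n_\tau=0$ and $c_\tau=1$.

In both cases $k_\tau$ determines $n_\tau$, $c_\tau$ and $\varphi_\tau$. Call a type *active* if $k_\tau>0$. Vertices of inactive type are isolated.

**Proposition 6.1.** *For any finite set of types, the series $w_\tau(j)$ with $\tau$ active and $0\le j\le(P-1)/2$ are algebraically independent over the $\mathbb C$-algebra generated by the series of inactive types.*

Types with different Euler characteristics will be separated by the growth of coefficients. For types with equal Euler characteristic we need an arithmetic fact.

**Lemma 6.2.** *For a finite set $\mathbf a$ of pairwise coprime integers $\ge2$, put $s(\mathbf a)=\sum_{a\in\mathbf a}(1-1/a)$. Suppose $\mathbf a\ne\mathbf a'$ and $s(\mathbf a)=s(\mathbf a')=s$. Then some $a$ in exactly one of the two sets satisfies $a(s-2)>2$.*

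*Proof.* Deleting common elements decreases $s$, so we may assume the sets are disjoint. Both are then nonempty. They have the same product, namely the denominator of $s$.

Sets of size $1$, $2$ and at least $3$ have $s<1$, $1<s<2$ and $s>2$, respectively. The only exception is $\{2,3,5\}$, with $s=59/30$, and no set of size 2 has this value. A set of size at most 2 is determined by its product and $s$. So both sets have at least three elements.

The two sets cannot both consist of prime powers. Say $\mathbf a=\{a_1<a_2<\cdots\}$ contains a number that is not a prime power. If $|\mathbf a|\ge4$, then $\max\mathbf a\ge7$ and $s-2>4/5$, which suffices.

If $|\mathbf a|=3$, we need $a_3(1-1/a_1-1/a_2)>3$. This holds in each of the possible cases:

* $(a_1,a_2)=(2,3)$ and $a_3\ge35$;
* $a_1=2$, $a_2\ge5$ and $a_3\ge15$;
* $a_1\ge3$ and $a_3\ge10$;
* $\mathbf a=\{5,6,7\}$. ∎

**Lemma 6.3.** *Take finitely many active types with the same ratio $k_\tau/K_\tau$. The series*
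$$f_{\tau,\xi}(T)=\sum_\alpha c_\tau(\alpha)Y_\tau(\alpha)\,(\xi T^{K_\tau})^{|\alpha|},\qquad\xi^P=1,$$
*are algebraically independent over $\mathbb C(z)[T]$.*

*Proof.* Suppose $\Pi$ is a nonzero relation of least total degree. Discard the types that do not occur in $\Pi$, and let $K$ be the least remaining $K_\tau$. Let $\mathcal T$ be the set of types with $K_\tau=K$. They have the same $n$, $c$ and $\kappa$, and distinct sets $\mathbf a_\tau$.

Evaluate the partial derivatives of $\Pi$ at the series, and write
$$\frac{\partial\Pi}{\partial f_{\tau,\xi}}(f)=\sum_j b_{\tau,\xi}(j)T^j.$$
By minimality, this is nonzero whenever $f_{\tau,\xi}$ occurs in $\Pi$. Choose $\tau_0\in\mathcal T$ and $0\le j_0<K$ so that some $b_{\tau_0,\xi}(j_0+Kj)$ is nonzero, and let $j_1$ be the least such $j$. By independence of characters, there is a residue $m_0$ modulo $P$ with
$$\sum_\xi b_{\tau_0,\xi}(j_0+Kj_1)\,\xi^{m_0-j_1}\ne0.\tag{6.1}$$
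Let $m\to\infty$ with $m\equiv m_0\pmod P$, and put $L=j_0+Km$. We examine the coefficient of $T^L$ in $\Pi(f)=0$. Below, $O(z^n)$ means order at least $n$ at $z=0$.

**Step 1: the dominant terms.** This step is a non-archimedean version of Bender's argument [Be]. Since $\|\alpha\|\le|\alpha|^2$, the coefficient of $T^j$ in $f_{\tau,\xi}$ has order at least $-j^2/K_\tau$ at $z=0$. Hence $b_{\tau,\xi}(j)$ has order at least $-j^2/K-O(1)$.

Expand the monomials of $\Pi(f)$. The terms in which no factor contributes $T$-degree greater than $L/2$ have order at least $-L^2/2K-O(1)$. The other terms add up to
$$\sum_{\tau,\xi}\ \sum_{j<L/2}b_{\tau,\xi}(j)\,[T^{L-j}]f_{\tau,\xi}.$$
Each summand has order at least $-(L-j)^2/K_\tau-j^2/K-O(1)$. For $\tau\notin\mathcal T$, this is at least $-(1-\varepsilon)Km^2$ for some fixed $\varepsilon>0$.

Now let $\tau\in\mathcal T$ and fix an integer $J$. Only the indices $j_0+Kj$ contribute, and those with $j>J$ contribute $O(z^{-Km^2+KJm})$. For $j\le J$, the same bound holds for partitions $\alpha$ of $m-j$ whose first column is shorter than $m-J$, because then $\|\alpha\|\le m(m-J-1)$.

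Each remaining partition is obtained by putting a column of length $m-i$ in front of a partition $\gamma$, where $i=j+|\gamma|\le J$. Call it $\alpha(m-i,\gamma)$. We have shown that
$$\sum_{\tau\in\mathcal T}\sum_\xi\sum_{j+|\gamma|\le J}b_{\tau,\xi}(j_0+Kj)\,\xi^{m-j}\,(cY_\tau)\big(\alpha(m-i,\gamma)\big)=O(z^{-Km^2+KJm}).\tag{6.2}$$

**Step 2: a linear relation between power series.** Put
$$E_\tau=\prod_{h\ge1}\Phi_\tau(z^h)\in\mathbb C[[z]],\qquad F_a(X)=\prod_{h\ge1}\big(1-(Xz^h)^{2A/a}\big),\qquad F_\tau=F_1^{2-d_\tau}\prod_{a\in\mathbf a_\tau}F_a.$$
With $q_a=z^{2A/a}$, Euler's identities give
$$F_a=\sum_n\frac{(-1)^nq_a^{n(n+1)/2}X^{2An/a}}{(1-q_a)\cdots(1-q_a^n)},\qquad F_a^{-1}=\sum_n\frac{q_a^{n}X^{2An/a}}{(1-q_a)\cdots(1-q_a^n)}.\tag{6.3}$$
In particular, $F_\tau\in\mathbb C(z)[[X]]$.

The hook lengths of $\alpha(m-i,\gamma)$ are those of $\gamma$, together with $m-i+1-r+\gamma_r$ for $1\le r\le m-i$. So, at $X=z^m$,
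$$z^{Km^2}Y_\tau(\alpha(m-i,\gamma))=E_\tau F_\tau(X)\,Y_\tau(\gamma)\,z^{-Ki^2}X^{2Ki}\,u_{\tau,i,\gamma}(X),$$
where
$$u_{\tau,i,\gamma}=\prod_{r=0}^{i-1}\Phi_\tau(Xz^{-r})^{-1}\prod_{r:\,\gamma_r>0}\frac{\Phi_\tau(Xz^{1-i-r+\gamma_r})}{\Phi_\tau(Xz^{1-i-r})}\in1+X\,\mathbb Z[z^{\pm1}][[X]].$$
Also, $c_{i,\gamma}(m)=c(\alpha(m-i,\gamma))/c(1^m)$ is a nonzero rational function of $m$. Define
$$R_\tau=\sum_{\xi,j,\gamma}b_{\tau,\xi}(j_0+Kj)\,\xi^{m_0-j}\,c_{i,\gamma}(m)\,Y_\tau(\gamma)\,z^{-Ki^2}X^{2Ki}\,u_{\tau,i,\gamma},\qquad i=j+|\gamma|.$$
This is a power series in $X$ with coefficients in $\mathbb C(z)\otimes_{\mathbb C}\mathbb C(m)$. By (6.1), the coefficient of $X^{2Kj_1}$ in $R_{\tau_0}$ is nonzero.

We claim that $\sum_{\tau\in\mathcal T}E_\tau F_\tau R_\tau=0$, with $m$ and $X$ treated as independent variables. Otherwise, let $X^n$ be the first power with a nonzero coefficient. That coefficient lies in $\mathbb C((z))\otimes\mathbb C(m)$, so its order at $z=0$ is the same for all large integers $m$. The left side of (6.2) then has order $-Km^2+nm+O(1)$ once $KJ>n$. This contradicts (6.2).

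Choose a $\mathbb C(z)$-linear map $\pi:\mathbb C((z))\to\mathbb C(z)$ with $\pi(E_{\tau_0})\ne0$. Applying it to each coefficient gives
$$\sum_{\tau\in\mathcal T}\pi(E_\tau)F_\tau R_\tau=0\qquad\text{in }\mathbb C(m,z)[[X]],\tag{6.4}$$
and the term for $\tau_0$ is nonzero.

**Step 3: poles at $z=1$.** Say that $\sum S_nX^n$ has *slope at most $\sigma$* if the pole of $S_n$ at $z=1$ has order at most $\sigma n+O(1)$. Such series form a ring. By (6.3), $F_a^{\pm1}$ has slope at most $a/2A$.

The order of $Y_\tau(\gamma)$ at $z=1$ is $(n_\tau-2)|\gamma|\ge-2|\gamma|$. Hence $b_{\tau,\xi}(j)$ has a pole of order at most $2j/K+O(1)$, and $R_\tau$ has slope at most $1/K$.

Call an integer $a\ge2$ *large* if $a\kappa>2$. Equivalently, $a/2A>\sigma_0$, where $\sigma_0=\max(1/K,1/2A)$. Equation (6.4) has the form
$$\sum_{\tau\in\mathcal T}S_\tau\prod_{a\in\mathbf a_\tau,\ a\text{ large}}F_a=0,\tag{6.5}$$
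where each $S_\tau$ has slope at most $\sigma_0$, and $S_{\tau_0}\ne0$. Since $\kappa=n-2+s(\mathbf a_\tau)$, Lemma 6.2 shows that distinct types in $\mathcal T$ have distinct sets of large elements.

We use the following observation: *if $S+F_aS'=0$, and $S,S'$ have slope less than $a/2A$, then $S=S'=0$.* To see this, substitute $X=(z-1)^{a/2A}X'$ and take leading coefficients in $z-1$. A nonzero series of smaller slope gives a nonzero polynomial in $X'$. By (6.3), $F_a$ gives $\exp\big(\frac a{2A}X'^{\,2A/a}\big)$, which is not a quotient of polynomials.

Apply the observation to the greatest $a$ occurring in (6.5). It splits (6.5) into two relations that do not involve $F_a$. Repeating this shows that every $S_\tau$ vanishes, a contradiction. ∎

*Proof of Proposition 6.1.* By finite Fourier inversion, we may replace the $w_\tau(j)$ by the series $\hat w_\tau(\xi)=\sum_j\xi^jw_\tau(j)$. Here $\xi$ runs over the $P$-th roots of unity up to inversion.

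For each rational $\theta>0$, we show that the series with $k_\tau/K_\tau=\theta$ are algebraically independent over the algebra generated by those of smaller ratio. The proposition then follows by induction on the ratio.

Let $\epsilon=\nu^{-1/g}$, where $g$ is a denominator of $\theta$, and substitute $y=T\nu^{-\theta}$. Then
$$\nu^{k_\tau|\lambda|}y^{K_\tau|\lambda|}=\nu^{(k_\tau-\theta K_\tau)|\lambda|}\,T^{K_\tau|\lambda|}.$$
By Lemma 4.1(a), the series of smaller ratio lie in $\mathbb C(z)[T][[\epsilon]]$. Those of ratio $\theta$ lie in $\mathbb C(z)[[T]][[\epsilon]]$ and satisfy
$$\hat w_\tau(\xi)\equiv f_{\tau,\xi}\,f_{\tau,\xi^{-1}}\pmod\epsilon.$$
By Lemma 6.3, these products are algebraically independent over $\mathbb C(z)[T]$. A relation over $\mathbb C(z)[T][[\epsilon]]$ would give a relation between them, by taking the lowest power of $\epsilon$ in its coefficients. ∎

## 7. Proofs of the main results

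**Lemma 7.1.** *Fix a rule, and suppose (5.1) holds for every odd prime $P$ and every $\omega$ with $\omega^P=1$. Then the active vertices of $\Gamma$ and of $\Gamma'$ span isomorphic weighted forests.*

*Proof.* Let $V_+$ and $V'_+$ be the sets of active vertices. They are unions of components. On $\mathcal V=V_+\sqcup V'_+$, consider the quadratic forms $\mathbf Q_1=\mathbf Q|_{V_+}\oplus0$ and $\mathbf Q_2=0\oplus\mathbf Q'|_{V'_+}$. Identity (5.1) reads
$$I_1\sum_{j\in(\mathbb Z/P)^{\mathcal V}}\omega^{\mathbf Q_1(j)/2}\prod_{v\in\mathcal V}w_v(j_v)=I_2\sum_{j\in(\mathbb Z/P)^{\mathcal V}}\omega^{\mathbf Q_2(j)/2}\prod_{v\in\mathcal V}w_v(j_v),$$
where $I_1,I_2$ are the contributions of the inactive vertices. They are nonzero, since their constant terms in $y$ equal 1.

By Proposition 6.1, we may compare coefficients of monomials in the active series. The monomial $\prod_vw_v(0)$ gives $I_1=I_2$.

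Let $\mathfrak G$ be the finite group of type-preserving signed permutations of $\mathcal V$. Suppose that $\mathbf Q_2\ne\mathbf Q_1\circ g$ for all $g\in\mathfrak G$. Then there is a vector $j^0$ of distinct positive integers with $\mathbf Q_2(j^0)\ne\mathbf Q_1(gj^0)$ for all $g$. Choose $P>2\max_v j_v^0$ dividing none of these differences. The monomial $\prod_vw_v(j^0_v)$ gives
$$\sum_{g\in\mathfrak G}\omega^{\mathbf Q_1(gj^0)/2}=\sum_{g\in\mathfrak G}\omega^{\mathbf Q_2(gj^0)/2}\qquad\text{whenever }\omega^P=1.$$
So the two multisets of exponents agree modulo $P$. This contradicts the choice of $P$.

Hence $\mathbf Q_2=\mathbf Q_1\circ g$ for some $g$. Neither $\mathbf Q|_{V_+}$ nor $\mathbf Q'|_{V'_+}$ has a zero row, so $g$ identifies $V'_+$ with $V_+$. It preserves the sets $\mathbf a_v$, the diagonal entries, and the absolute values of the other entries. Those other entries are nonnegative, so the weighted forests are isomorphic. ∎

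*Proof of Theorem 2.* Let $M$ and $M'$ be quantum equivalent. Apply Proposition 5.1 and Lemma 7.1 with Rule I. The forests of $M\#M$ and $M'\#M'$ then have the same components with at least one edge, counted with multiplicity. So the same holds for the forests of $M$ and $M'$. By Lemma 2.1, the corresponding prime summands agree.

Since the quantum invariants are multiplicative and nonzero, we may cancel these summands. The remaining manifolds are quantum equivalent, and their forests have no edges. Every $Q_{vv}$ is now nonzero. Rule II$_+$ matches the vertices with $Q_{vv}>0$, and Rule II$_-$ matches those with $Q_{vv}<0$. Lemma 2.1 completes the proof. ∎

*Proof of Theorem 1.* By Theorem 2, it remains to separate $\pm\Sigma$ from the other graph homology spheres. The manifolds $S^3$, $\Sigma$ and $-\Sigma$ have different Casson invariants, and the invariants $\tau^2_M$ at prime levels determine the Casson invariant [Mu].

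Let $M$ be aspherical. Fix a large $N$ and let $p\to\infty$.

For $\pm\Sigma$ we have $\kappa=-1/30$. Since $|\chi_\lambda(z^A)|=O(p^{N^2/2})$, Lemma 4.2 gives $|W(\lambda)|=O(p^{N^2/60})$. There are at most $p^N$ weights in $\mathcal C_p$. So (3.2) and (3.3) give
$$\max_\psi|\delta_\psi(\rho)\,\tau^N_{\pm\Sigma}(\psi(1))|=O(p^{2N}).$$

For $M$, Lemma 4.4 and (3.3) bound the corresponding maximum from below by a positive constant times
$$\prod_vp^{(\kappa_vN^2-(n_v-1)N+1)/2}.$$
The total exponent exceeds $2N$ when $N$ is large. So $M$ is not quantum equivalent to $\pm\Sigma$. ∎

*Proof of Corollary 3.* (a) The exteriors of such knots $K,K'$ are graph manifolds. If the knots have the same Vassiliev invariants, they have the same Kontsevich integral. By the rational surgery formula [BL], their $1/n$-surgeries have the same LMO invariant for every $n\geq1$.

For $n\ge2$ these surgeries are irreducible [GL], so they are graph homology spheres. By Theorem 1 they are homeomorphic. For large $n$, the $1/n$-surgery determines $K$ as an unoriented knot [La, Theorem 1.1]. Finally, knots of zero simplicial volume are built from the unknot by cabling and connected sum, so they are invertible.

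(b) The link is an irreducible graph manifold, and its oriented homeomorphism type determines the minimal good resolution graph [Ne]. Apply Theorem 1. ∎

## References

[BL] D. Bar-Natan, R. Lawrence, *A rational surgery formula for the LMO invariant*, Israel J. Math. 140 (2004).

[Be] E. A. Bender, *An asymptotic expansion for the coefficients of some formal power series*, J. London Math. Soc. 9 (1975).

[EN] D. Eisenbud, W. Neumann, *Three-dimensional link theory and invariants of plane curve singularities*, Ann. of Math. Studies 110 (1985).

[Fu] L. Funar, *Torus bundles not distinguished by TQFT invariants*, Geom. Topol. 17 (2013).

[GL] C. Gordon, J. Luecke, *Only integral Dehn surgeries can yield reducible manifolds*, Math. Proc. Cambridge Philos. Soc. 102 (1987).

[GLM] R. Guralnick, M. Larsen, C. Manack, *Low degree representations of simple Lie groups*, Proc. Amer. Math. Soc. 140 (2012).

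[HL] K. Habiro, T. T. Q. Lê, *Unified quantum invariants for integral homology spheres associated with simple Lie algebras*, Geom. Topol. 20 (2016).

[Ko] K. Koike, *On the decomposition of tensor products of the representations of the classical groups: by means of the universal characters*, Adv. Math. 74 (1989).

[KLO] T. Kuriya, T. T. Q. Lê, T. Ohtsuki, *The perturbative invariants of rational homology 3-spheres can be recovered from the LMO invariant*, J. Topol. 5 (2012).

[La] M. Lackenby, *Every knot has characterising slopes*, Math. Ann. 374 (2019).

[Le1] T. T. Q. Lê, *An invariant of integral homology 3-spheres which is universal for all finite type invariants*, Amer. Math. Soc. Transl. Ser. 2, 179 (1997).

[Le2] T. T. Q. Lê, *Quantum invariants of 3-manifolds: integrality, splitting, and perturbative expansion*, Topology Appl. 127 (2003).

[LMO] T. T. Q. Lê, J. Murakami, T. Ohtsuki, *On a universal perturbative invariant of 3-manifolds*, Topology 37 (1998).

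[Li] Y. Liu, *On Hempel pairs and Turaev–Viro invariants*, arXiv:2303.14775.

[MM] G. Massuyeau, D. Moussard, *A splicing formula for the LMO invariant*, arXiv:2001.03358.

[Mu] H. Murakami, *Quantum SO(3)-invariants dominate the SU(2)-invariant of Casson and Walker*, Math. Proc. Cambridge Philos. Soc. 117 (1995).

[Ne] W. Neumann, *A calculus for plumbing applied to the topology of complex surface singularities and degenerating complex curves*, Trans. Amer. Math. Soc. 268 (1981).

[Oh] T. Ohtsuki (ed.), *Problems on invariants of knots and 3-manifolds*, Geom. Topol. Monogr. 4 (2002).
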